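\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathbb B}
\newcommand{\sphere}{{\bf S}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fil}{fill}

\begin{document}

\title[Constricting horns and metric conicalness]{Constricting horns and metric conicalness of complex singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the metrically conic complex isolated singularities in every dimension. A constricting horn is a subanalytic family of small spheres in the links which can only be filled by discs of much larger diameter. We prove that a germ is inner bi-Lipschitz homeomorphic to the cone over its link if, and only if, it has no constricting horn. We also show that every isolated hypersurface singularity of dimension at least two whose link is a homology sphere has a choking horn. This gives a metric form of Mumford's theorem in all dimensions: a normal hypersurface germ which is inner bi-Lipschitz homeomorphic to a Euclidean space is smooth.
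\end{abstract}

\maketitle

\section{Introduction}

Every complex analytic germ is homeomorphic to the cone over its link. The germ is \emph{metrically conic} when the homeomorphism can be chosen bi-Lipschitz for the \emph{inner metric}, which is defined by the lengths of paths in the germ. Curves always have this property, but Birbrair and Fernandes \cite{BF} found surfaces which do not. Birbrair, Neumann and Pichon \cite{BNP} then proved that a normal surface singularity is metrically conic exactly when it has no fast loop.

In higher dimensions several obstructions are known. They include separating sets \cite{BFN}, the choking horns of Birbrair, Fernandes, Grandjean and O'Shea \cite{BFGO}, and the fast cycles studied in \cite{BFG} and by Kerner and Mendes \cite{KM1,KM2}. To our knowledge, no general converse has been available beyond surfaces.

We consider two questions.\\
- Is there an obstruction whose absence forces an isolated singularity, of any dimension, to be metrically conic?\\
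- Normal hypersurface germs homeomorphic to $\R^{2n}$, $n\geq 3$, realize infinitely many inner Lipschitz types \cite{BFGO,KM1}. Can a singular one have the Euclidean type?

The answer to the first question is yes. A choking horn is a family of spheres of diameter $o(t)$, in the links of radius $t$, whose fillings have diameter at least of order $t$. For a \emph{constricting horn} we ask only that the filling discs be much larger than the spheres. Comparing two rates in this way is in the spirit of moderately discontinuous homotopy \cite{FHP}. Our main result says that \emph{constricting horns are the only obstruction to metric conicalness} (Theorem \ref{thm:main}). Equivalently, an isolated complex singularity is metrically conic as soon as it is linearly locally contractible. For general metric spaces this condition is far from producing bi-Lipschitz parameterizations \cite{Se,La}. Choking horns alone do not suffice, as a threefold in Section \ref{sec:comments} shows.

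The answer to the second question is no (Theorem \ref{thm:mumford}). Indeed, every isolated hypersurface singularity of dimension at least two with a homology sphere link has a choking horn (Theorem \ref{thm:sphere}). For the outer metric, Lipschitz regularity implies smoothness by \cite{BFLS,Sa}. Fernandes and Sampaio \cite{FS} deduced smoothness from linear local contractibility, or from the absence of choking cycles, when the link is a homotopy sphere and the inner and outer metrics are equivalent. We make no assumption on the outer metric, nor the assumption of \cite{KM1} that the germ is a perturbation of a given weighted homogeneous one.

The proof of Theorem \ref{thm:main} is an induction on the dimension of the slices of a Lipschitz stratification. A sequence of slices changes shape at only finitely many scales. Complex geometry shows that the limit at each of these scales is a Euclidean space, and Sullivan's deformation theorem carries this back to the slices with uniform constants.

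\medskip
\noindent Notes: 1- In contrast with \cite{BFGO}, bi-Lipschitz homeomorphisms are not required to be subanalytic. We do not claim that the one given by Theorem \ref{thm:main} is.\\
2- Subanalytic means globally subanalytic. The letters $c$ and $C$ denote positive constants which may change from line to line.

\section{Elementary properties of constricting horns}\label{sec:elem}

Let $X\subset\C^N$ be a small compact representative of a complex analytic germ at $0$, of pure dimension $n$ and smooth outside $0$. Its $t$-link is $X_t=X\cap\{|x|=t\}$. Diameters are inner diameters, and all points considered are close to $0$.

Following \cite{BFGO}, a \emph{horn} is a continuous subanalytic family of maps $\phi_t\colon\sphere^p\to X_t$, with $p\geq1$ and $0\leq t\leq t_0$, whose image has a half-line as tangent cone. It is \emph{choking} if, for small $t$, every chain in $X_t$ bounded by the cycle $\phi_t$ has diameter at least $ct$. Let $\fil(\phi_t)\in[0,\infty]$ be the infimum of the diameters of the singular discs in $X_t$ which extend $\phi_t$.

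\begin{definition}
A horn is \emph{constricting} if $\fil(\phi_t)/\diam(\phi_t)\to\infty$ as $t\to0$. The germ $X$ is \emph{linearly locally contractible} if there is $C$ such that, for $x\in X$ and $r\leq|x|/C$, the inner ball of center $x$ and radius $r$ contracts to a point in the concentric ball of radius $Cr$.
\end{definition}

\begin{theorem}\label{thm:main}
For a pure-dimensional complex analytic germ $X$ with an isolated singularity, the following conditions are equivalent:
\begin{enumerate}
\item $X$ is metrically conic;
\item $X$ has no constricting horn;
\item $X$ is linearly locally contractible.
\end{enumerate}
\end{theorem}

This section proves everything except $(3)\Rightarrow(1)$.

Cover $X$ by finitely many pancakes $P_1,\dots,P_l$. These are compact subanalytic sets whose inner and outer metrics are equivalent. Choose a subanalytic metric $d_0$ on $X$ equivalent to the inner one \cite{KO}. As in \cite{BM}, the map $x\mapsto(x,d_0(x,P_1),\dots,d_0(x,P_l))$ is a bi-Lipschitz embedding of $X$, with its inner metric, in $\R^q=\C^N\times\R^l$. We translate it so that it fixes $0$, and \emph{we identify $X$ with its image}.

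Let $\pi\colon\R^q\to\C^N$ be the projection. We write $\|\cdot\|$ and $B(x,r)$ for the norm and open balls of $\R^q$. We write $|\cdot|$ and $\B(x,r)$ for those of $\C^N$, usually omitting $\pi$. Thus $\|\cdot\|$ measures the inner metric up to a constant, and $|\cdot|$ measures the outer one. The map $\pi$ is bi-Lipschitz on each pancake. Chaining pancakes gives, as in \cite{BFGO},
\begin{equation}\label{eq:diam}
\diam Z\leq C\diam\pi(Z)\quad\text{for every connected }Z\subset X,
\end{equation}
where the right side is the outer diameter. Hence horns have diameter $o(t)$, and choking horns are constricting.

Fix a complex analytic Lipschitz stratification $X=X^n\supset\dots\supset X^0=\{0\}$ \cite{Mo,Pa}. A vector field is \emph{stratified} if it is tangent to the strata. Lipschitz constants of vector fields refer to the outer metric. We use the extension property of such stratifications: if $X^{i-1}\subset Z\subset X^i$, a stratified $L$-Lipschitz field on $Z$ extends to a stratified $CL$-Lipschitz field on $X$.

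\begin{lemma}\label{lem:fields}
For each small $\eta>0$ there is $c>0$ with the following property. Let $x\in X$ and suppose that $\B(x,r)$ misses $X^j$. Then there is a point $p\in\B(x,\eta r)$, in a stratum $S$ of dimension $>j$, such that each unit vector $e\in T_pS$ extends to a stratified $(cr)^{-1}$-Lipschitz field which is within $\eta$ of $e$ on $X\cap\B(x,cr)$.
\end{lemma}

\begin{proof}
Let $\delta_i$ be the minimum of $r$ and the outer distance from $x$ to $X^i$, so that $\delta_j=r$ and $\delta_n=0$. Put $\theta=\eta/4C$, and take the first $i>j$ with $\delta_i\leq\theta\delta_{i-1}$. Then $\delta=\delta_{i-1}\geq\theta^nr$. Let $p$ be a point of $X^i$ nearest to $x$. The field equal to $e$ at $p$ and to $0$ on $X^{i-1}$ has a $(2C/\delta)$-Lipschitz extension. This extension is within $\eta$ of $e$ on $\B(x,\theta\delta)$.
\end{proof}

\begin{definition}
Let $\ell\colon\C^N\to\C^j$ be given by $j$ orthonormal linear forms. Let $x\in X$, $0<r\leq|x|$ and $M=X\cap\ell^{-1}(\ell(x))$. We call $(M,x,r)$ a \emph{$\Lambda$-slice of codimension $j$} if the real coordinate fields of $\C^j$ lift to stratified fields on $X\cap\B(x,r)$ with norm at most $\Lambda$ and Lipschitz constant at most $\Lambda/r$.
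\end{definition}

In $\B(x,r)$ the set $M$ is a complex manifold of dimension $n-j$. The set $M\cap X^j\cap\B(x,r)$ is discrete and belongs to a fixed subanalytic family, so its cardinality is uniformly bounded. If $y\in M$ and $\B(y,s)\subset\B(x,r)$, then $(M,y,s)$ is again a $\Lambda$-slice.

\begin{lemma}\label{lem:product}
For a $\Lambda$-slice there is a stratum-preserving map $\mathcal R\colon X\cap\B(x,cr)\to M\cap\B(x,r)$, equal to the identity on $M$, with the following property. The map $(\mathcal R,\ell)$ sends $X\cap B(x,cr)$, in a $C$-bi-Lipschitz way for $\|\cdot\|$, onto a subset of $M\times\C^j$ which contains the ball of radius $r/C$ about $(x,\ell(x))$. The constants depend only on $X$ and $\Lambda$.

The same holds for $M=X_{|x|}$ and $r=|x|$, with the real function $|\cdot|$ in place of $\ell$.
\end{lemma}

\begin{proof}
Follow the flows of the lifted fields, one after the other, until $\ell$ takes the value $\ell(x)$. This defines $\mathcal R$, and the reversed flows give the inverse of $(\mathcal R,\ell)$. The flows are defined on all of $X\cap\B(x,cr)$ for times up to $cr$, and are uniformly outer Lipschitz. So they multiply lengths of paths in $X$ by a bounded factor, which gives the inner estimates.

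For the link, apply Lemma \ref{lem:fields} with $j=0$. The angle between $p$ and $T_pS$ tends to zero as $p\to0$, by Whitney's condition (b). So we obtain an almost radial field on $\B(x,c|x|)$. Normalize it and argue as before.
\end{proof}

\begin{lemma}\label{lem:select}
Let $x_k\to0$, $R_k\leq|x_k|$, $r_k=o(R_k)$ and $p\geq1$. Suppose that for each $k$ some map $\sphere^p\to X_{|x_k|}\cap B(x_k,r_k)$ is not null-homotopic in $X_{|x_k|}\cap B(x_k,R_k)$. Then $X$ has a constricting horn. If $R_k=c|x_k|$ and the maps are not null-homologous there, then $X$ has a choking horn.
\end{lemma}

\begin{proof}
By Hardt's theorem, the parameters $(x,r/R,R/|x|)$ split into finitely many subanalytic sets over which the pair $(X_{|x|}\cap B(x,R),X_{|x|}\cap B(x,r))$ is subanalytically trivial. One of these sets contains infinitely many of the given parameters. Curve selection provides an arc in it, parameterized by $t=|x|$, along which $r/R\to0$. In the second case we keep $R=c|x|$. Transport a subanalytic representative of one of the given maps along this arc. The result is the required horn.
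\end{proof}

\begin{proof}[Proof of $(1)\Rightarrow(3)\Leftrightarrow(2)$]
The cone over a closed smooth manifold satisfies (3), and (3) is bi-Lipschitz invariant. By Lemma \ref{lem:product}, condition (3) is equivalent to the same condition for the balls $X_{|x|}\cap B(x,r)$. It therefore implies (2).

Assume (2). By Lemma \ref{lem:select} there is $C$ such that, for $r\leq|x|/C$ and $1\leq p\leq2n$, every $p$-sphere in $X_{|x|}\cap B(x,r)$ contracts in $X_{|x|}\cap B(x,Cr)$. This also holds for $p=0$, as we see by applying $\mathcal R$ to short paths in $X$. Each ball has the homotopy type of a finite complex of dimension $<2n$. Contracting it one skeleton at a time gives (3).
\end{proof}

\section{Lipschitz charts and their stability}

Let $A\subset\R^q$ be closed. An \emph{$L$-chart of size $r$} at $z\in A$ is an $L$-bi-Lipschitz map $\varphi$ from the open ball of radius $r$ in $\R^D$ into $A$, with $\varphi(0)=z$, whose image contains $A\cap B(z,r/L)$. It restricts to $L$-charts of all smaller sizes. It also yields a $KL$-chart of size $Kr$ for $K\geq1$, and $L$-charts of size $r/2$ at all points of $A\cap B(z,r/2L)$. By the Arzel\`a--Ascoli theorem, $L$-charts pass to local Hausdorff limits.

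We use three results of Lipschitz topology. The first and the third hold in every dimension, including four.

\smallskip
\noindent{\bf (S1)} \emph{Deformation} (\cite{Su}, in the quantitative form of \cite[\S3]{TV}; see also \cite{Lu}). Given $D,L,\eta$ there is $L'$, and for each $\kappa>0$ there is $\delta>0$, with the following property. Let $K$ be a compact subset of the unit ball of $\R^D$, and $U$ its $\eta$-neighborhood. Let $h\colon U\to\R^D$ be $L$-bi-Lipschitz and $\delta$-close to the identity. Then some $L'$-bi-Lipschitz homeomorphism of $\R^D$, $\kappa$-close to the identity, equals $h$ on $K$ and the identity outside $U$.

Uniformity in $K$ is obtained by replacing $K$ with a union of cubes of a fixed grid.

\noindent{\bf (S2)} \emph{Uniqueness} (\cite{Su}, \cite[\S4]{TV}). Homeomorphic Lipschitz manifolds without boundary, of dimension $\neq4$, are homeomorphic by a locally bi-Lipschitz map.

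\noindent{\bf (S3)} \emph{Schoenflies theorem} (\cite[\S7]{LV}). Let $h$ be a bi-Lipschitz embedding in $\R^D$ of a neighborhood of $\sphere^{D-1}$. Then $h|\sphere^{D-1}$ extends to a bi-Lipschitz map from the closed ball onto the compact region bounded by $h(\sphere^{D-1})$.

\smallskip
The next lemma is a scale-invariant form of the usual gluing argument based on (S1), compare \cite{TV}. Let $w(z)$ be either $\|z\|$ or $1+\|z\|$. For $0\leq\alpha<\beta\leq\infty$ put $T(\alpha,\beta)=\{\alpha<w<\beta\}$.

\begin{lemma}\label{lem:stab}
Given $L$ and $q$ there are $\varepsilon>0$ and $L'$ with the following property. Let $A,A'\subset\R^q$ be closed. Suppose that each point $z\in T(\alpha/2,2\beta)$ of either set has a $D$-dimensional $L$-chart of size $w(z)$ in that set, and lies within $\varepsilon w(z)$ of the other set. Then there is an $L'$-bi-Lipschitz open embedding $f\colon A\cap T(\alpha,\beta)\to A'$, with $\|f(z)-z\|\leq w(z)/10$, whose image contains $A'\cap T(2\alpha,\beta/2)$.
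\end{lemma}

\begin{proof}
Constants depend only on $L$ and $q$, and $o(1)$ refers to $\varepsilon\to0$. Call a map \emph{small} if it moves each $z$ by $o(1)w(z)$.

A small embedding of $A\cap\overline B(z,\lambda w(z))$ in $A'$, with $\lambda<1/4$ fixed, covers $A'\cap B(z,\lambda w(z)/2)$. Indeed, a point of the latter set is joined to the image by a path in $A'$ of diameter $o(1)w(z)$. By invariance of domain, the frontier of the image comes from the boundary sphere, so the path misses it.

Put $\sigma=L^{-4}/100$. For $z\in A\cap T(\alpha,\beta)$ there is a small $L^4$-bi-Lipschitz embedding $g_z\colon A\cap B(z,\sigma w(z))\to A'$. To see this, take a sequence of counterexamples, translated and rescaled so that $z=0$ and $w(z)=1$. Along a subsequence the two sets have the same limit in $B(0,1/2)$, and their charts $\varphi_k,\varphi'_k$ converge to charts $\varphi,\varphi'$ of this limit at $0$. Then $\varphi'_k\varphi'^{-1}\varphi\varphi_k^{-1}$ has the required properties, a contradiction.

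Put $\tau=\sigma/100$. Choose a maximal family $z_i\in A\cap T(\alpha,\beta)$ with $\|z_i-z_{i'}\|\geq\tau\min(w(z_i),w(z_{i'}))$ for $i\neq i'$, and set $B_i(\lambda)=A\cap B(z_i,\lambda\tau w(z_i))$. The $B_i(1)$ cover $A\cap T(\alpha,\beta)$. Color the indices with $m=m(q)$ colors so that the $B_i(20)$ of any one color are disjoint. Let $\lambda_a=3-a/m$, and let $U_a(\lambda)$ be the union of the $B_i(\lambda)$ of colors $\leq a$. We construct inductively small $L_a$-bi-Lipschitz maps $f_a\colon U_a(\lambda_a)\to A'$, starting with the empty map.

Let $U'=U_a((\lambda_a+\lambda_{a+1})/2)$. For $i$ of color $a+1$, let $K_i$ be the closure of $U'\cap B_i(3)$. The map $g_{z_i}^{-1}f_a$ is defined and small on the $cw(z_i)$-neighborhood of $K_i$ in $A$. Apply (S1) in the chart at $z_i$. We obtain a small, uniformly bi-Lipschitz homeomorphism $H_i$, supported in $B_i(4)$ and equal to $g_{z_i}^{-1}f_a$ on $K_i$.

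The maps $f_a|U'$ and $g_{z_i}H_i|B_i(3)$ agree on overlaps. Let $f_{a+1}$ be their union, restricted to $U_{a+1}(\lambda_{a+1})$. Two points of this set at distance less than $cw$ lie together in $U'$ or in one $B_i(3)$. For all other pairs, smallness gives the bi-Lipschitz estimate. This completes the induction. Take $f=f_m$; the statement about its image follows from the covering property above.
\end{proof}

\section{Charts on slices}\label{sec:charts}

In this section and the next, $X$ is linearly locally contractible. By Lemma \ref{lem:product}, every $\Lambda$-slice $(M,x,r)$ inherits this property:
\begin{equation}\label{eq:llc}
M\cap B(y,s)\text{ contracts in }M\cap B(y,Cs)
\end{equation}
for $y\in M\cap B(x,r/2)$ and $s\leq cr$. Constants may depend on $X$ and $\Lambda$, but not on the slice.

\begin{proposition}\label{prop:charts}
For each $\Lambda$ there is $L$ such that every $\Lambda$-slice $(M,x,r)$ has an $L$-chart of size $r$ at $x$.
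\end{proposition}

We first deduce the main theorem.

\begin{proof}[Proof of $(3)\Rightarrow(1)$ in Theorem \ref{thm:main}]
In codimension $0$, the proposition gives uniform charts of $X$ of size $\|x\|$ at each $x\neq0$. Let $\mathcal C_t\subset\R^q$ be the infinite straight cone over $X_t$. The map $(y,\lambda)\mapsto\lambda y/t$ from $X_t\times(t/2,2t)$ to $\mathcal C_t$ is bi-Lipschitz, uniformly in $t$. By Lemma \ref{lem:product} and homogeneity, $\mathcal C_t$ has charts of size $\|z\|$ at each $z\neq0$, with a constant independent of $t$.

The subanalytic family $t^{-1}X_t$ has a Hausdorff limit as $t\to0$. So for small $t$, Lemma \ref{lem:stab} applies to $\mathcal C_t$ and $X$, with $w=\|\cdot\|$, $\alpha=0$ and $\beta=t$. The resulting map extends to a bi-Lipschitz homeomorphism of germs $(\mathcal C_t,0)\to(X,0)$. Since the link is a closed smooth manifold, $\pi$ is bi-Lipschitz from $\mathcal C_t$ onto the cone over the link in $\C^N$, and the inner and outer metrics of that cone are equivalent.
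\end{proof}

We prove Proposition \ref{prop:charts} by descending induction on the codimension $j$. If $j=n$, then $M$ is discrete in $\B(x,r)$, and \eqref{eq:llc} gives $M\cap B(x,cr)=\{x\}$. From now on $j<n$, \emph{the proposition is assumed in codimension $j+1$}, slices have codimension $j$, and $D=2(n-j)$.

\begin{lemma}\label{lem:free}
If $M\cap X^j\cap\B(x,r)=\emptyset$, then $M$ has a $C$-chart $\varphi$ of size $r$ at $x$. Moreover, there is a unit vector $e\in\ker\ell$ such that, for any unit $e'\in\ker\ell$ with $|e'-e|\leq c$, we may choose $\varphi$ with $\langle\pi(\varphi(u)-x),e'\rangle=c(u_1+iu_2)$.
\end{lemma}

\begin{proof}
Since $\mathcal R$ preserves strata, $\B(x,cr)$ misses $X^j$. Apply Lemma \ref{lem:fields}. As $\dim S>j$, there is a unit vector $e\in T_pS\cap\ker\ell$. Extend $e$ and $ie$ to stratified fields, and put $\ell'=(\ell,\langle\cdot,e'\rangle)$. Applying $\ell'$ to the $2j$ old fields and the two new ones gives a matrix
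\[
\begin{pmatrix}I&O(\eta)\\O(\Lambda)&I+O(\eta)\end{pmatrix}
\]
with $(C/r)$-Lipschitz entries. For $\eta$ small its inverse is bounded. So $\ell'$ defines a $\Lambda'$-slice $(M',x,cr)$ of codimension $j+1$. Lemma \ref{lem:product} identifies $M$ near $x$ with $M'\times\C$, and $M'$ has a chart by induction.
\end{proof}

The following lemma is the heart of the proof. It is established in Section \ref{sec:limits}.

\begin{lemma}\label{lem:key}
Given $\Lambda$ and $L$ there is $L'$ with the following property. Let $(M,x,r)$ be a $\Lambda$-slice and $0<a\leq r$. If $M$ has an $L$-chart of size $a+\|y-x\|$ at each $y\in M\cap B(x,r/2)$, then it has an $L'$-chart of size $r$ at $x$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:charts}]
For each $p\in M\cap X^j\cap\B(x,r)$ and each pancake $P$ meeting $M$, choose a point $p_P\in P\cap M$ nearest to $p$ in the outer metric. These points form a set $F$ of bounded cardinality. For $y\in P\cap M$ we have $\|y-p_P\|\leq C|y-p_P|\leq2C|y-p|$.

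We prove by induction on $m$ that there is $L_m$ with the following property: if $y\in M$, $\B(y,s)\subset\B(x,r)$, and $F'=F\cap B(y,s)$ has at most $m$ points, then $M$ has an $L_m$-chart of size $s$ at $y$. This implies the proposition. For $m=0$ the ball $\B(y,s/2C)$ misses $M\cap X^j$, and Lemma \ref{lem:free} applies.

Let $F'$ have $m\geq1$ points, and let $\eta<1/8$ be a constant to be chosen. If $F'\not\subset B(y,\eta s)$, apply the induction hypothesis to $B(y,\eta s)$. Otherwise pick $p\in F'$.

If $m\geq2$, let $2a$ be the largest distance in $\R^q$ between points of $F'$. For $z\in M\cap B(p,s/4)$, the ball $B(z,\max(a,\|z-p\|))$ contains fewer than $m$ points of $F$. If $m=1$, choose $a$ so small that $M$ has $C$-charts of size $a$ at all points of $M\cap B(p,a)$. This is possible with a uniform $C$, because $X$ and $M$ are smooth at $p$.

In both cases Lemma \ref{lem:key} applies to $(M,p,s/2)$. It gives a chart of size $s/2$ at $p$, with a constant independent of $\eta$. For $\eta$ small enough, this yields a chart at $y$.
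\end{proof}

\section{Limits of slices}\label{sec:limits}

Suppose Lemma \ref{lem:key} is false. Then there are $\Lambda$-slices $(M_k,x_k,r_k)$ and numbers $a_k$ which satisfy its hypothesis with a fixed $L$, while $M_k$ has no $k$-chart of size $r_k$ at $x_k$. Fix a non-principal ultrafilter on $\mathbb N$. Limits in $k$, and the words ``almost all $k$'', refer to it.

A \emph{scale} is a sequence $\rho=(\rho_k)$ of positive numbers. Write $\rho\ll\rho'$ if $\rho_k/\rho'_k\to0$. Two scales are \emph{comparable} if neither is $\ll$ the other. The closed subsets of $\R^q$ containing $0$ form a compact space for the metric
\[
\mathfrak d(A,A')=\sup_z\frac{|\dist(z,A)-\dist(z,A')|}{1+\|z\|^2},
\]
which induces local Hausdorff convergence. Put $W_\rho=\lim\rho_k^{-1}(M_k-x_k)$.

\begin{lemma}\label{lem:scales}
There are finitely many scales $a=a^0\ll\dots\ll a^m$, with $a^m$ comparable to $r$, and cones $Y_i$, such that $W_\rho=Y_i$ whenever $a^i\ll\rho\ll a^{i+1}$.
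\end{lemma}

\begin{proof}
The function $h(\tau,\rho)=\mathfrak d(\rho^{-1}(M-x),\rho'^{-1}(M-x))$, where $\tau=(\ell,x,\rho')$, is bounded and subanalytic. We apply the preparation theorem \cite{Pa,LR}. On each of finitely many pieces of its domain, $h$ is a uniformly continuous function of finitely many bounded terms $A(\tau)|\rho-\theta(\tau)|^\alpha$, with $\alpha\in\Q$.

Fix a sequence $\tau_k$. For $\rho\ll|\theta|$ the limit of such a term does not depend on $\rho$. For $\rho\gg|\theta|$, either $\alpha=0$, or the limit is zero outside one comparability class. So $\lim h(\tau_k,\rho_k)$ takes at most $m_0$ values on any family of pairwise incomparable scales, with $m_0$ independent of $(\tau_k)$.

An infinite subset of a compact metric space contains a point whose distances to the other points take more than $m_0$ values. Hence there is no infinite family of pairwise incomparable scales with pairwise distinct $W_\rho$. Take a maximal such family, which is finite. For scales incomparable to all its members, $W_\rho$ takes finitely many values. Since $h$ is continuous in $\rho$, the intermediate value theorem shows that $W_\rho$ is constant on each interval of scales left by the family. The constant value is a cone, because $W_{\lambda\rho}=\lambda^{-1}W_\rho$.
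\end{proof}

It is enough to pass from $a^i$ to $a^{i+1}$. Indeed, uniform charts of size $a^{i+1}_k$ at $x_k$ restore the hypothesis of Lemma \ref{lem:key} for $a^{i+1}$, with a larger $L$, and after $m$ steps we have a contradiction. So write $a=a^i$, $b=a^{i+1}$, and
\[
A_k=a_k^{-1}(M_k-x_k),\qquad W=W_a,\qquad Y=Y_i,\qquad\Sigma=Y\cap\{\|z\|=1\}.
\]
The set $W$ has $L$-charts of size $1+\|z\|$, and $Y\setminus0$ has $L$-charts of size $\|z\|$.

For each $\varepsilon$ there is $K$ such that, for almost all $k$, we have $\mathfrak d(\lambda^{-1}A_k,Y)<\varepsilon$ for all $\lambda\in[K,b_k/Ka_k]$. Otherwise a diagonal choice would contradict Lemma \ref{lem:scales}. In particular $\lambda^{-1}W\to Y$ as $\lambda\to\infty$. Since also $A_k\to W$, Lemma \ref{lem:stab} gives, for almost all $k$, uniformly bi-Lipschitz embeddings
\[
f_k\colon W\cap B(0,4cb_k/a_k)\longrightarrow A_k
\]
whose images contain $A_k\cap B(0,cb_k/a_k)$. It also gives a bi-Lipschitz map
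\[
h\colon Y\cap\{\|z\|>R_0\}\longrightarrow W
\]
onto the complement of a compact set. Through $f_k$, the next proposition provides the required charts of size $b_k$. It thus completes the proofs of Lemma \ref{lem:key} and Theorem \ref{thm:main}.

\begin{proposition}\label{prop:W}
The set $W$ is bi-Lipschitz homeomorphic to $\R^D$.
\end{proposition}

We record three properties of $W$.

\smallskip
(a) By \eqref{eq:llc} and the maps $f_k$, each ball of $W$ contracts in the concentric ball $C$ times as large. So the manifold $W$ is contractible.

(b) Each of $W$ and $Y$ is a finite union of closed sets, the limits of the pancakes, on which $\pi$ is bi-Lipschitz. So $\pi$ has finite fibers on both, and $\|z\|\leq C(1+|\pi(z)|)$ on $W$.

(c) The outer distance to $x_k$ has boundedly many critical values on $M_k\cap\B(x_k,r_k)$. So there is $\rho_0$ such that any compact interval in $[\rho_0,\infty)$ contains no critical value of $|\pi|$ on $A_k$, for almost all $k$. For a real number $\rho\geq\rho_0$, the component of $0$ in $A_k\cap\{|\pi|\leq\rho\}$ is then a smoothly bounded Stein domain of complex dimension $D/2$. Let $\Omega_\rho\subset W$ be its preimage by $f_k$. By \eqref{eq:diam} and \eqref{eq:llc},
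\[
W\cap B(0,\rho/C)\subset\Omega_\rho\subset B(0,C\rho)
\]
for large $\rho$, with $C$ independent of $\rho$ and $k$. We use finitely many $\rho$ at a time, with one suitable $k$.

\smallskip
Complex dimension two needs a separate argument.

\begin{lemma}\label{lem:surface}
If $D=4$, then $W$ is homeomorphic to $\C^2$.
\end{lemma}

\begin{proof}
\noindent{\tt Claim 1.} $W$ is a smooth affine surface, and $F=p\circ\pi\colon W\to\C^2$ is a finite morphism for a suitable linear map $p$.

A set of real dimension $i$ in a fixed subanalytic family has volume at most $CR^i$ in balls of radius $R$. By the theorems of Bishop and Stoll (see \cite{Ch}), the surfaces $\pi(A_k)$ therefore converge to an algebraic surface $V\supset\pi(W)$. Choose $p\colon\C^N\to\C^2$ with $|v|\leq C(1+|p(v)|)$ on $V$. It is finite on $V$ and on the cone of $V$ at infinity, which contains $\pi(Y)$. By (b), $F$ is proper on $W$ and has finite fibers on $W$ and on $Y$.

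In any bounded region, $p$ has finite fibers on $\pi(A_k)$ for almost all $k$. By the same theorems, its critical curves converge to an algebraic curve, possibly empty. Let $\Delta\subset\C^2$ be the image of this curve.

Consider a ball $U$ with closure disjoint from $\Delta$. For $R$ large and almost all $k$, the part of $A_k\cap\{|\pi|<R\}$ above $U$ consists of boundedly many disjoint sheets. Above a smaller ball these sheets are uniformly Lipschitz sections, by the Cauchy estimates. They stay a definite distance apart, by \eqref{eq:llc}, because a path joining two sheets must leave the region above $U$. Passing to the limit, $F$ is a finite unramified covering over $\C^2\setminus\Delta$.

By (b), $F^{-1}(\Delta)$ has topological dimension at most $2$. So it is nowhere dense in the $4$-manifold $W$, and does not separate it locally. Hence the points of $W$ over $u\in\Delta$ correspond to the components of the covering near $u$. That is, $W$ is the canonical completion of the covering. By the Grauert--Remmert theorem, this is a normal affine surface finite over $\C^2$. Being a topological manifold, it is smooth by Mumford's theorem \cite{Mu}.

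\smallskip
Let $\overline W$ be the normalization of $\mathbb P^2$ in the function field of $W$, and let $E=\overline W\setminus W$.

\smallskip
\noindent{\tt Claim 2.} The curve $E$ is irreducible and the pair $(\overline W,E)$ is log canonical.

After a linear change, a given point at infinity of $\C^2$ is the origin of the coordinates $(t,v)=(1/u_1,u_2/u_1)$. Put
\begin{align*}
G_\epsilon(t)&=F^{-1}\{(t,v):|v|\leq\epsilon\},\\
Q_\epsilon(t)&=F^{-1}\{(t',v):|t'-t|\leq\epsilon|t|,\ |v|\leq\epsilon\}.
\end{align*}
Fix $\epsilon$ small. For $\epsilon'<\epsilon$ and sufficiently small $t\neq0$, the inclusions $G_{\epsilon'}(t)\subset G_\epsilon(t)\subset Q_\epsilon(t)$ are homotopy equivalences. This is because $\Delta$ misses the region $\epsilon'\leq|v|\leq\epsilon$, and the function $t$ has no small critical value.

If $\epsilon'$ and $t$ are small, the components of $G_{\epsilon'}(t)$ have diameter at most an arbitrarily small multiple of $1/|t|$. Otherwise, rescaling by $|t|$ would give a nontrivial continuum in a fiber of $F|Y$. By (a), these components contract in $Q_\epsilon(t)$. So the components of $G_\epsilon(t)$ are discs.

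Make the base change $t=s^d$, with $d$ divisible by the multiplicities of $t$ along $E$, and normalize. At a point above the given one, the curve $\{s=0\}$ is reduced, and its Milnor fiber is a union of components of $G_\epsilon(t)$. By \cite{BG}, a Milnor fiber of a reduced curve germ is connected, and has $b_1=0$ only if the curve is smooth. So both the curve and the surface are smooth. Thus $(\overline W,E)$ is locally the quotient of $(\C^2,\text{line})$ by a finite group acting freely off the line. Such a pair is log canonical and $E$ is locally irreducible. Since $E$ supports an ample divisor, it is connected. The claim follows.

\smallskip
A contractible smooth affine surface has trivial Picard group and only constant units \cite{Fu}. Let $\omega$ be a nowhere vanishing regular $2$-form on $W$. If $\omega$ had at most a simple pole along $E$, it would be logarithmic on a log resolution, by Claim 2. Its class in $H^2(W,\C)=0$ would then be nonzero \cite{De}. So the pole has order at least $2$.

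A logarithmic pluricanonical form is therefore $g\omega^{\otimes m}$, with $g$ regular on $W$ and vanishing along $E$. This forces $g=0$. So $W$ is factorial, has constant units, and has logarithmic Kodaira dimension $-\infty$. By the theorem of Fujita, Miyanishi and Sugie (see \cite{Mi}), $W\cong\C^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:W}]
\noindent{\tt Claim 1.} $\Sigma$ is homotopy equivalent to $\sphere^{D-1}$.

The contractible manifold $W$ is $\Sigma\times(R_0,\infty)$ outside a compact set. By duality, $\Sigma$ has the cohomology of $\sphere^{D-1}$. This is enough when $D=2$. When $D=4$, $\Sigma$ is simply connected by Lemma \ref{lem:surface}.

Let $D\geq6$. The Stein domain $\Omega_\rho$ is obtained from its boundary by attaching handles of index $\geq D/2\geq3$. Hence $W\setminus\operatorname{int}\Omega_\rho$ is simply connected, like $W$. For large $\rho$ and larger $R_1$, this set lies between $\Sigma\times(R_1,\infty)$ and $\Sigma\times(R_0,\infty)$. So $\Sigma$ is simply connected.

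\smallskip
\noindent{\tt Claim 2.} $(Y,0)$ is bi-Lipschitz homeomorphic to $(\R^D,0)$.

Let $D\neq4$. The quotient of $Y\setminus0$ by $z\mapsto2z$ is a closed Lipschitz manifold homotopy equivalent to $\sphere^{D-1}\times\sphere^1$, and hence homeomorphic to it. For $D\geq6$ this follows from Farrell's fibering theorem, the Poincar\'e conjecture and the stable homeomorphism theorem; see \cite{KS}. By (S2) the homeomorphism may be taken locally bi-Lipschitz. After composition with a diffeomorphism, it lifts to $G\colon Y\setminus0\to\R^D\setminus0$ with $G(2z)=2G(z)$. Such a map is globally bi-Lipschitz.

Let $D=4$. We show that $\Sigma$ is a Lipschitz manifold. Write $Y=W_\rho$ with $a\ll\rho\ll b$, and take $z\in Y\setminus0$. By (b), $\pi(z)\neq0$. Replacing $z$ by a positive multiple, we may assume that $\pi(z)$ is not a limit of the rescaled points of $M_k\cap X^j\cap\B(x_k,r_k)$, of which there are boundedly many.

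Lemma \ref{lem:free} then applies, with radius $c\rho_k$, at points converging to $z$. Choose the vectors $e'$ there so that the limit form $\lambda=\langle\pi(\cdot),e'\rangle$ does not vanish at $z$. We obtain a chart of $Y$ at $z$ in which $\lambda$ is an affine submersion. So $Y\cap\{\operatorname{Re}(\lambda/\lambda(z))=1\}$ is a Lipschitz $3$-manifold near $z$, and radial projection gives a chart of $\Sigma$. By Claim 1, Perelman's theorem and (S2), $\Sigma$ is bi-Lipschitz homeomorphic to $\sphere^3$. Now take cones.

\smallskip
\noindent{\tt Claim 3.} Every bounded subset of $W$ has a bi-Lipschitz embedding in $\R^D$.

Let $D\neq4$. By Claim 2, the one-point compactification of $W$ is a manifold. It is a homotopy sphere, so $W$ is homeomorphic to $\R^D$, and (S2) applies.

Let $D=4$. Take $\rho<\rho'<\rho''$ with $\rho$, $\rho'/\rho$ and $\rho''/\rho'$ large. By (c), the inclusion of $\partial\Omega_{\rho'}$ in $\Omega_{\rho''}\setminus\operatorname{int}\Omega_\rho$ is a homotopy equivalence. It factors through a set $h(\Sigma\times(R_1,R_2))$. So $\partial\Omega_{\rho'}$ is connected and simply connected, and is therefore diffeomorphic to $\sphere^3$. A Stein domain bounded by $\sphere^3$ is diffeomorphic to the $4$-ball \cite{El}. Since $\rho'$ is arbitrarily large, the claim follows.

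\smallskip
By Claim 2 and the map $h$, there is a bi-Lipschitz map $h'$ from $\{u\in\R^D:|u|>1/2\}$ onto the complement of a compact subset of $W$. By Claim 3 and (S3), $h'|\sphere^{D-1}$ extends to a bi-Lipschitz map from the closed unit ball onto the compact region which $h'(\sphere^{D-1})$ bounds in $W$. Together with $h'$ on $\{|u|\geq1\}$, this gives a homeomorphism $\R^D\to W$. It is locally bi-Lipschitz, as one sees in charts, and bi-Lipschitz outside a compact set. Hence it is bi-Lipschitz.
\end{proof}

\section{Hypersurface singularities with spherical links}

This section depends only on Section \ref{sec:elem}.

\begin{theorem}\label{thm:sphere}
Let $X\subset\C^{n+1}$, $n\geq2$, be a hypersurface germ with an isolated singular point. If its link is an integral homology sphere, then $X$ has a choking horn. In particular, $X$ is not metrically conic.
\end{theorem}

We first draw the consequence announced in the introduction.

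\begin{theorem}\label{thm:mumford}
A normal complex hypersurface germ which is inner bi-Lipschitz homeomorphic to $(\R^{2n},0)$ is smooth.
\end{theorem}

\begin{proof}
Suppose the singular locus is nonempty, of dimension $j\leq n-2$. Near a general point of a $j$-dimensional component, the germ is bi-Lipschitz homeomorphic to $M\times\C^j$ \cite{Mo}. Here the transversal section $M$ is a hypersurface of dimension $n-j\geq2$ with an isolated singular point. Since $M\times\C^j$ is a topological manifold, the link of $M$ is a homology sphere. As a Lipschitz retract of $M\times\C^j$, the germ $M$ is linearly locally contractible. So it has no choking horn, contrary to Theorem \ref{thm:sphere}.
\end{proof}

We shall show that a hypersurface without choking horns degenerates to a special weighted homogeneous isolated complete intersection singularity (ICIS), whose link cannot be a homology sphere.

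Write $X=\{f(x,z)=0\}$ with $x\in\C^n$. Here $f$ is a Weierstrass polynomial in $z$, whose degree $m\geq2$ is the multiplicity, and which has no term in $z^{m-1}$. For $d\geq1$ put
\[
\mathcal X_d=\{(s,x,z):s^{-dm}f(s^dx,s^dz)=0\}.
\]
A \emph{degeneration} of $X$ is a holomorphic map $\mathcal X\to\mathcal X_d$ with finite fibers which is an isomorphism over $\{s\neq0\}$. As in \cite{BFGO,KM1}, vanishing cycles produce horns.

\begin{lemma}\label{lem:vanishing}
Let $y$ be a point of a degeneration with $s=0$ and $x\neq0$. Suppose the Milnor fiber of $s$ at $y$ has a nonzero homology class represented by a sphere of positive dimension. Then $X$ has a choking horn.
\end{lemma}

\begin{proof}
Let $U'\subset U$ be small Milnor balls at $y$. For small $s>0$ the inclusion of fibers $U'_s\subset U_s$ is a homotopy equivalence, and $(s,x,z)\mapsto s^d(x,z)$ embeds $U_s$ as an open subset of $X$. Since the degeneration has finite fibers, the image of $\partial U$ in $\mathcal X_d$ stays away from the image of $y$. So, for $U'$ small, $U_s$ contains the inner ball of radius $cs^d$ about each point of $U'_s$.

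Shrink $U'$ and let $s\to0$. By \eqref{eq:diam} we obtain spheres of diameter $o(s^d)$, at distance of order $s^d$ from $0$, which are not null-homologous in these balls. The flow of Lemma \ref{lem:product} pushes them into links by a homotopy of size $o(s^d)$. Now apply Lemma \ref{lem:select}.
\end{proof}

Let $K$ be the completion of the fraction field of $\C\{x\}$ for the order valuation $\nu$. If $e$ divides $m$, the \emph{approximate root} of $f$ of degree $m/e$ is the polynomial part of the expansion of $f^{1/e}$ at $z=\infty$. It is monic and lies in $\C\{x\}[z]$. The next lemma is a version of the theory of Abhyankar and Moh \cite{AM}. We include a proof because the residue field of $K$ is not algebraically closed.

\begin{lemma}\label{lem:roots}
Suppose $f$ is irreducible over $K$, and let $\theta$ be a root. There is a factorization $m=k_1\cdots k_g$, with all $k_i\geq2$, which has the following property. Let $f_i$ be the approximate root of degree $k_1\cdots k_{i-1}$, and $w_i=\nu(f_i(\theta))$. Then $w_1\geq1$, $w_{i+1}>k_iw_i$, and for $a_J\in K$,
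\[
\nu\Bigl(\sum_{0\leq j_i<k_i}a_Jf_1(\theta)^{j_1}\cdots f_g(\theta)^{j_g}\Bigr)=\min_J\Bigl(\nu(a_J)+\sum_i j_iw_i\Bigr).
\]
\end{lemma}

\begin{proof}
Use the absolute value $|\cdot|=2^{-\nu}$ on $\overline K$. Let $\rho_1>\dots>\rho_g>\rho_{g+1}=0$ be the distances between roots of $f$. An \emph{$i$-disc} is a closed disc of radius $\rho_i$ centered at a root. The Galois group acts isometrically, and transitively on the roots. So each $i$-disc contains the same number $k_i\geq2$ of $(i+1)$-discs.

We show that $f_i$ has one root in each $i$-disc. Choose a root of $f$ in each $i$-disc, and let $\psi$ be the monic polynomial with these roots. Take $\rho$ slightly larger than $\rho_i$. Let $\|\cdot\|_\rho$ be the maximum of the Gauss norms on the concentric discs of radius $\rho$. Comparing linear factors gives $\|f-\psi^e\|_\rho<\|\psi\|_\rho^e$, where $e=m/\deg\psi$.

By Lagrange interpolation, the remainder of a polynomial $P$ modulo $\psi$ has norm at most $\|P\|_\rho$. Since $\psi$ has the same Gauss norm on each disc, the quotient has norm at most $\|P\|_\rho/\|\psi\|_\rho$. Take polynomial parts in
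\[
f^{1/e}=\psi+\sum_{l\geq1}\binom{1/e}{l}\frac{(f-\psi^e)^l}{\psi^{el-1}}.
\]
Only finitely many terms contribute, and we get $\|f_i-\psi\|_\rho<\|\psi\|_\rho$. So $f_i$ has exactly one root in each disc of radius $\rho$. Now let $\rho$ decrease to $\rho_i$.

On the $i$-disc containing a root $\alpha$ of $f_i$ we have $f_i(z)=f_i'(\alpha)(z-\alpha)(1+\epsilon)$ with $|\epsilon|<1$. The number $c_i=|f'_i(\alpha)|$ is the product of the distances to the other $i$-discs, so it is independent of $\alpha$. Divide $f_i$ by a constant of absolute value $c_i\rho_i$ and take residues. The resulting function is constant on each $(i+1)$-disc, and takes $k_i$ distinct values on those inside one $i$-disc.

By iterated Vandermonde determinants, the monomials in these functions with exponents $j_i<k_i$ form a basis of the functions on the $m$ roots. For $P\in K[z]$, the value $|P|$ is the same at all the roots. This gives $|f_i(\theta)|=c_i\rho_i$ and the displayed formula. Finally, $c_1\rho_1=\rho_1\leq|\theta|\leq2^{-1}$, and $c_{i+1}=c_i^{k_i}\rho_i^{k_i-1}$. These give the inequalities.
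\end{proof}

\begin{lemma}\label{lem:A2}
Let $Z=\{P_1=\dots=P_{g-1}=P=0\}$ be a weighted homogeneous ICIS of positive dimension. Let $b$ be a smooth point of $T=\{P_1=\dots=P_{g-1}=0\}$ with no zero coordinate. Suppose that some polynomial $P'$ of the same weight as $P$ defines an $A_2$ singularity on $T/\C^*$ at the image of $b$. Then the link of $Z$ is not a rational homology sphere.
\end{lemma}

\begin{proof}
For general small $\tau$, replacing $P$ by $P'+\tau P$ gives an ICIS $Z'$ with a diffeomorphic link. The orbifold $V=(Z'\setminus0)/\C^*$ contains a Milnor fiber $G$ of $A_2$, over which the Seifert bundle is trivial. If $\dim V=0$, then $G$ has three points and the link is disconnected.

Suppose $r=\dim V>0$ and the link is a rational homology sphere. Then $H^*(V,\Q)$ is generated by the Euler class, which vanishes on $G$. So $H_r(G,\Q)\to H_r(V,\Q)$ is zero. But $G$ contains two $r$-cycles with intersection number $\pm1$.
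\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Suppose $X$ has no choking horn.

\smallskip
\noindent{\tt Claim 1.} $f$ is irreducible over $K$.

Let $\mathcal X$ be the normalization of $\mathcal X_d$, with $d$ so divisible that the fiber $\{s=0\}$ is reduced. It is a degeneration because $X$ is normal. The finite map $(s,x)$ is open on $\mathcal X$, and has a single point over $(s,0)$ for $s\neq0$. So it has a single point $o$ over $(0,0)$.

The components of $\{s=0\}$ at $o$ correspond to the irreducible factors of the equation of $\mathcal X_d$ over $\operatorname{Frac}(\C\{x\})((s))$. The field $K$ embeds in this field by $x\mapsto s^dx$. So if $f$ is reducible over $K$, there are at least two components. By Grothendieck's connectedness theorem \cite[XIII]{Gr}, two of them meet in dimension $n-1\geq1$. At a general point of the intersection, the Milnor fiber of $s$ has the homotopy type of that of a transversal section. The latter is a smoothing of a reduced singular curve, so it has $b_1>0$ \cite{BG}. This contradicts Lemma \ref{lem:vanishing}.

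\smallskip
We may now use Lemma \ref{lem:roots}. Note that $f_1=z$, and put $f_{g+1}=f$. Successive division gives $f_{i+1}=F_i(x,f_1,\dots,f_i)$, where $F_i-u_i^{k_i}$ is a $\C\{x\}$-linear combination of monomials $u_1^{j_1}\cdots u_i^{j_i}$ with $j_l<k_l$. Thus $X$ is defined in $\C^{n+g}$ by the equations $F_i(x,u)=u_{i+1}$, where $u_{g+1}=0$.

Give weight $1$ to the variables $x$ and weight $w_i$ to $u_i$. By Lemma \ref{lem:roots}, all terms of $F_i$ have weight at least $k_iw_i$. Let $P_i$ be the part of that weight, and let $Y=\{P_1=\dots=P_g=0\}$. By the same lemma, the graded ring of $\mathcal O_{X,0}$ for $\nu$ is free over $\C[x]$ on the monomials with $j_i<k_i$. So it equals $\C[x,u]/(P_1,\dots,P_g)$, which is therefore a domain. So is its subring generated by $x,u_1,\dots,u_{g-1}$. This subring is the coordinate ring of $T=\{P_1=\dots=P_{g-1}=0\}\subset\C^{n+g-1}$.

\smallskip
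\noindent{\tt Claim 2.} $Y$ is an ICIS, and its link is a homology sphere.

Let $d$ be a common denominator of the $w_i$. The equations
\[
s^{-dk_iw_i}\bigl(F_i(s^dx,s^{dw_1}u_1,\dots,s^{dw_i}u_i)-s^{dw_{i+1}}u_{i+1}\bigr)=0,\qquad1\leq i\leq g,
\]
define a degeneration of $X$ with central fiber $Y$, because $w_{i+1}>k_iw_i$. Suppose the singular locus of $Y$ has a component of positive dimension. A transversal section at a general point of it is a singular ICIS of positive dimension. Its Milnor fiber is a nontrivial bouquet of spheres \cite{Lo}, which contradicts Lemma \ref{lem:vanishing}.

So $Y$ is an ICIS, and for small $s\geq0$ the fibers meet the unit sphere in a trivial family. By weighted dilation, the part of this family with $0<s<s_0$ is a punctured neighborhood of $0$ in $X$. Hence the links of $X$ and $Y$ are homotopy equivalent.

\smallskip
We now derive a contradiction. Let $\Gamma_i=\Z+\Z w_1+\dots+\Z w_i$. Since the graded ring is a domain, $u_i$ does not divide $P_i$, and so $k_iw_i\in\Gamma_{i-1}$. Thus each element of $\Gamma_{g-1}$ can be written as $\alpha+\sum_{i<g}j_iw_i$, with $\alpha\in\Z$ and $0\leq j_i<k_i$. Also $\sum_{i<g}(k_i-1)w_i\leq w_g-w_1$.

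Put $k=k_g$ and $e=[\Gamma_g:\Gamma_{g-1}]$, a divisor of $k$. By the preceding remarks, there are monomials $M_0$ and $M_1$ in $x_1,u_1,\dots,u_{g-1}$ of weights $kw_g$ and $ew_g$. The exponent of $x_1$ in $M_0$ is at least $(k-1)w_g+w_1$. So this integer is at least $3$, unless $g=1$, $k=2$ and $w_1=1$. In that case $Y$ is a nondegenerate quadric cone. Its link is the unit tangent bundle of $\sphere^n$, which is not a homology sphere.

In the remaining cases take a general point $b\in T$ with $x_1=1$. Its coordinates are nonzero, and the functions $y_i=x_i/x_1-x_i(b)$, $2\leq i\leq n$, are local coordinates on $T/\C^*$. The expression
\[
H=M_0\,(y_2^3+y_3^2+\dots+y_n^2)
\]
is a polynomial of weight $kw_g$.

Suppose $e<k$, and put $v=u_g^e/M_1$. Then $M_1^{k/e}(v-1)^2+H$ is a polynomial of weight $kw_g$. It defines an $A_2$ singularity on $(T\times\C)/\C^*$ at a point over $b$ with $v=1$. By Lemma \ref{lem:A2}, this contradicts Claim 2.

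Suppose $e=k$. The subgroup of $\C^*$ fixing $x,u_1,\dots,u_{g-1}$ acts on $u_g$ by the $k$-th roots of unity. So $P_g=u_g^k-P$, with $P$ independent of $u_g$. Let $p$ be a prime dividing $k$. The fixed locus in $Y$ of the $p$-th roots of unity is $Z=T\cap\{P=0\}$. It is an ICIS of dimension $n-1\geq1$, since $dP_g=-dP$ along it. By Smith theory its link is a homology sphere modulo $p$, hence a rational homology sphere. This contradicts Lemma \ref{lem:A2} with $P'=H$.
\end{proof}

\section{Further comments}\label{sec:comments}

The authors of \cite{BFGO} expected further obstructions to appear in more complicated germs. The following threefold shows that ``constricting'' cannot be replaced by ``choking'' in Theorem \ref{thm:main}. Let $a$ and $b$ be general forms of degrees $4$ and $6$ in $x\in\C^3$, and let
\[
X=\{uv=a(x),\ u^3+v^3=b(x)\}\subset\C^5.
\]
By Bertini's theorem this is an ICIS, with weights $(1,1,1,2,2)$. Identify $X_t$ with $X_1$ by the weighted action. The rescaled inclusions $t^{-1}X_t\subset\C^5$ converge uniformly to the map $(x,u,v)\mapsto(x/|x|,0,0)$, which has finite fibers on $X_1$. So a connected subset of $X_t$ has diameter $o(t)$ exactly when its copy in the manifold $X_1$ has diameter $o(1)$. Hence $X$ has no choking horn.

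Near a common zero of $a$ and $b$ with $x_1=1$, the functions $x_1,a,b$ are coordinates on $\C^3$. Consider there the loop in $X$ given by $x_1=1$, $u=\epsilon e^{i\theta}$ and $v=\epsilon e^{-i\theta}$. Along it $a=\epsilon^2$ and $b=O(\epsilon^3)$. After weighted dilation by $\epsilon^2$, the loop has diameter $O(\epsilon^5)$ and lies at distance at least $c\epsilon^4$ from $\{a=0\}$. Every disc filling it meets $\{u=0\}\subset\{a=0\}$. So $X$ has a constricting horn and is not metrically conic.

Two questions remain open here. The first is whether the homeomorphism in Theorem \ref{thm:main} can be chosen subanalytic; Sullivan's deformation theorem gives no such control. The second is whether Theorem \ref{thm:mumford} holds for normal germs of any codimension. Our proof needs a hypersurface in order to obtain, from approximate roots, a degeneration to a complete intersection.

\end{document}
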